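# Exponential Fermi acceleration in an open set of smooth time-dependent billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $d\ge12$ there is a nonempty open set of smooth, periodically moving billiards in which a set of initial conditions of infinite measure accelerates exponentially. The tables are star-shaped, and real-analytic ones are included. No Markov approximation, noise or symmetry is assumed. The particle glides along a closed geodesic of the boundary and follows it through a cycle with more period doublings than period halvings. We give an open criterion for such a cycle to accelerate, and we construct a cycle that satisfies it.

## I. Introduction

A particle that collides repeatedly with moving walls can gain unlimited energy, an effect that goes back to Fermi [1]. For smooth periodic wall motion the growth is at most exponential in time. The question is whether this rate is attained by many orbits in many billiards.

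Gelfreich and Turaev [2] obtained exponentially accelerating orbits from horseshoes, but these orbits form a null set. Acceleration of whole ensembles was predicted and observed when the frozen billiards are not ergodic [3–5]. Batistić [6] argued that it occurs in a generic billiard with mixed phase space, and Pereira and Turaev [7] reached a similar conclusion for smooth Hamiltonians. These arguments replace the dynamics by a random process. Proofs for sets of positive measure were given by Zhou [8] and by Karagulyan and Zhou [9], for rectangles with moving slits whose motion is in exact resonance with the particle. We know of no proof for an open set of billiards with smooth boundary, which any claim of generic acceleration in an open class would call for.

In this paper we give one. Moving billiards carry the $C^\infty$ topology in space and time, and $v$ denotes the speed of the particle.

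**Theorem 1.** *For every $d\ge12$ there is a nonempty open set $\mathcal U$ of smooth, $1$-periodic, star-shaped billiards in $\mathbb R^d$ with the following property. For each of them there are a constant $C$ and a set $\mathcal E$ of initial conditions, of infinite Liouville measure, on which*
$$C^{-1}4^t\le v(t)/v(0)\le C\,4^t\qquad\text{for all }t\ge0 .$$

Being open, $\mathcal U$ contains real-analytic billiards. The mean speed of any ensemble that gives positive probability to $\mathcal E$ grows exponentially. The theorem does not cover the planar tables studied in [6].

The mechanism is as follows. A fast particle that grazes the wall follows a geodesic of the wall. Near an elliptic closed geodesic, the product of speed and length is an adiabatic invariant. At a period doubling the particle moves to a geodesic twice as long, and this product doubles. If the long geodesic is then deformed into the original one, the speed has doubled. The difficulty is that the deformation meets third-order resonances, which can eject the particle and cannot be removed by a small perturbation. We go around them by inserting further halvings and doublings.

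Several tools are borrowed: the normal form for grazing rays [10], the relation between such rays and geodesics (see [11]), the generic period doubling [12], averaging across a separatrix [13], and corrugations in the manner of Nash [14]. The idea that a periodic adiabatic cycle can drive a system deterministically up an energy ladder appears, for quantum systems, in [15].

## II. Theory

### A. Accelerating chains

Let $\Omega(t)\subset\mathbb R^d$ be a bounded domain with smooth boundary $\Sigma(t)$, smooth and $1$-periodic in $t$. Put $n=d-2$. Reflections are elastic in the frame of the wall, so the flow preserves Liouville measure wherever it is defined.

A closed geodesic of the frozen hypersurface $\Sigma$ is *gliding* if its curvature vector in $\mathbb R^d$ never vanishes and points into $\Omega$. It is *elliptic* if its $2n$ multipliers are simple and lie on the unit circle.

Near an elliptic geodesic of length $2\pi\ell$ there are canonical coordinates $(\theta,J,z)$ on $T^*\Sigma$, with $z=(q_j,p_j)_{j\le n}$, in which the momentum $P$ satisfies
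$$\ell\,|P|=J+\sum_j\nu_jI_j+O(|z|^3),\qquad I_j=\tfrac12(q_j^2+p_j^2). \tag{1}$$
The actions $J,I_j$ are homogeneous of degree one in $P$. These coordinates come from Fermi coordinates by a scaling and a Floquet transformation [16], and they depend smoothly on parameters. The *exponents* $\nu_j$ are defined modulo $1$, with signs fixed by (1). A *resonance of order* $|k|=\sum|k_j|$ is a relation $k\cdot\nu\in\mathbb Z$ with $0\ne k\in\mathbb Z^n$.

Suppose that at $t=t_*$ a closed geodesic $\gamma$ has a double multiplier $-1$ with a Jordan block. Call this mode $(q,p)$ *critical* and the others *spectators*. Assume that the spectators are elliptic, with $2k\cdot\nu\notin\mathbb Z$ for $0<|k|\le L_0$. The integer $L_0$ depends only on $d$ and is fixed in Sec. II D. On the double cover of $\gamma$ the normal form, recalled there, gives $\ddot q=-\partial_qV$ with
$$V=-\tfrac12a_2(t-t_*)q^2+\tfrac14a_4q^4+\dots \tag{2}$$

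The bifurcation is *supercritical* if $a_2\ne0$ and $a_4>0$. In that case $\gamma$ is elliptic on one side of $t_*$. On the other side there is an elliptic geodesic $\gamma'$ close to $\gamma$ traversed twice, corresponding to the two wells of $V$ [12]. We call $\gamma$ the *core*, the passage $\gamma\to\gamma'$ a *doubling*, and the passage $\gamma'\to\gamma$ a *halving*.

**Definition.** An *accelerating chain* is a division of the time circle into finitely many open intervals, each carrying a smooth family of elliptic gliding geodesics. Consecutive families are joined by a supercritical doubling or halving of a gliding geodesic. We require:

- **(C1)** Each interval carries weights $m_j>0$ such that $m\cdot k=0$ for every third-order resonance $k$ occurring on it.
- **(C2)** There is $M$ such that, at every fourth-order resonance, some derivative of $k\cdot\nu(t)$ of order between $1$ and $M$ is nonzero.
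- **(C3)** At a junction no spectator weight increases. The critical weight at most doubles at a doubling, and falls by at least a factor two at a halving.
- **(C4)** The number $D$ of doublings minus the number of halvings is positive.

At a small distance $\Delta$ from a junction, the critical exponent is at distance $\asymp\sqrt\Delta$ from $0$ or $1/2$. Together with the nonresonance of the spectators this gives
$$\operatorname{dist}(k\cdot\nu,\mathbb Z)\ge c\sqrt\Delta\qquad(0<|k|\le4). \tag{3}$$
Supercritical bifurcations persist under perturbation, and so does (3). On the remaining compact time intervals all the conditions are open. Hence **possessing an accelerating chain with a given $D$ is an open property**.

**Theorem 2.** *If a billiard has an accelerating chain, then $v(t)\asymp2^{Dt}v(0)$ for $t\ge0$, uniformly on a set of initial conditions of infinite measure.*

### B. Gliding motion

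Near the wall, let $x$ be the foot point and $y\ge0$ the distance to it. Let $P$ and $P_y$ be the tangential momentum and the normal momentum relative to the wall (Appendix A). Let $\mathrm{II}$ be the second fundamental form for the inward normal, so that $\mathrm{II}(P,P)>0$ near a gliding geodesic. Define
$$Y=\frac{\big(\frac12P_y^2+y\,\mathrm{II}(P,P)\big)^{3/2}}{\mathrm{II}(P,P)},\qquad W=\sum_jm_jI_j .$$
Up to a constant factor, $Y$ is the action of the bouncing motion.

Take $t=0$ inside an interval of the chain. Put $\delta=\min\{1/100,1/(20M)\}$ and, for large $J_0$, consider at $t=0$ the set
$$\mathcal T=\{J\ge J_0,\quad W\le J^\delta,\quad Y\le J^\delta\}.$$
Its section at fixed $J$ has volume $\asymp J^{(n+1)\delta}$, so $\mathcal T$ has infinite measure.

**Proposition.** *Let $\varepsilon=2^{-j}$. Consider the points of $\mathcal T$ with $1\le\varepsilon J<2$, and exclude a set of measure $O(\varepsilon^{d-1})$. The remaining orbits are defined for one period, satisfy $v\asymp J$ during it, and end with*
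$$J_1=2^DJ\,\big(1+O(\varepsilon^{1/10})\big),\qquad W_1\le W+o(J^\delta),\qquad Y_1=Y(1+o(1)). \tag{4}$$

For the proof we multiply all momenta and actions by $\varepsilon$ and use the fast time $s=t/\varepsilon$. With $\eta=\varepsilon^{1-\delta}$, we then have $J\asymp1$ and $W,Y=O(\eta)$. Each estimate below is made for as long as these bounds hold with larger constants. Its conclusion shows that they continue to hold.

**Lemma 1.** *There are a canonical change of variables, moving $(x,P)$ by $O(\varepsilon^{0.66})$, and a quantity $\zeta$ with $\zeta^{3/2}=Y(1+o(1))$, with the following properties. While $(x,P)$ stays in a compact set where $\mathrm{II}(P,P)>0$ and $s\le1/\varepsilon$, the orbit is defined and $\zeta$ changes by a factor $1+O(\varepsilon^{10d})$. Up to errors $O(\varepsilon^{10d})$, the pair $(x,P)$ obeys Hamilton's equations for a smooth function*
$$K(x,P,t,\varepsilon,\zeta)=\tfrac12|P|_t^2+O(\varepsilon+\zeta),$$
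*with $\zeta$ frozen at its initial value.*

The proof is in Appendix A. The lemma gives the last relation in (4). We put $\mu=\varepsilon+\zeta=O(\varepsilon^{0.66})$, and omit the errors of Lemma 1 wherever they are smaller than those retained.

### C. Between bifurcations

**Lemma 2.** *There is $\kappa>0$, depending only on $d$, such that on the part of a chain interval at distance at least $\varepsilon^\kappa$ from its ends, $W$ changes by $o(\eta)$ and $J$ by $O(\varepsilon^{1/10})$.*

*Proof.* First let the distance to the ends be bounded below. Put $a=\sqrt\eta$, so that $|z|=O(a)$ and $\varepsilon^{0.5}\le a\le\varepsilon^{0.495}$. The time dependence of the coordinates (1) adds a term $O(\varepsilon)$ to $K$. With $\omega=J/\ell^2$,
$$K=\frac{J^2}{2\ell^2}+\omega\sum_j\nu_jI_j+O(|z|^3+\mu).$$

Give $z$ degree one and $\varepsilon,\zeta$ degree two, and put $w_j=(q_j+ip_j)/\sqrt2$. The monomial $w^\alpha\bar w^\beta e^{il\theta}$ commutes with $W$ exactly when $m\cdot k=0$, where $k=\alpha-\beta$. Its divisor is $\lambda=l-k\cdot\nu$. If $m\cdot k\ne0$ and $|\alpha|+|\beta|\le3$, then $\lambda$ never vanishes, by ellipticity and (C1).

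Successive Lie transformations therefore remove all such terms up to total degree five. They also remove, to the same degree, the $\theta$-dependence of the terms independent of $z$. The time dependence of a generator contributes only terms of higher degree. These transformations change $z$ and $J$ by $O(\mu+a^2)$, and so change $W$ by $O(\eta\varepsilon^{0.15})$.

Let $K_4$ be the quartic part of the new Hamiltonian at $\varepsilon=\zeta=0$. Then
$$\frac{dJ}{ds}=O(a^3),\qquad \frac{dW}{ds}=\{W,K_4\}+O(a^5+\mu^2a^2+\mu^3a).$$
Over the time $1/\varepsilon$, the change of $J$ is $O(\varepsilon^{0.48})$, and the error term changes $W$ by $O(\eta\varepsilon^{0.3})$.

The bracket is a sum of terms $G=g(J,t)w^\alpha\bar w^\beta e^{il\theta}$ of degree four, with $k\ne0$ and with $g$ rapidly decreasing in $l$. Each satisfies $dG/ds=i\omega\lambda G+O(a^5)$, with summable constants. Let $\rho=\varepsilon^{1/10}$. Take a smooth function $\chi(\lambda/\rho)$ that vanishes near $\lambda=0$ and equals $1$ for $|\lambda|\ge\rho$. Then
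$$\frac d{ds}\frac{\chi G}{i\omega\lambda}=\chi G+O\Big(\frac{a^5}\rho+\frac{\varepsilon a^4}{\rho^2}\Big),$$
so $\int\chi G\,ds=O(\eta\varepsilon^{0.3})$. By (C2), the inequality $|\lambda|\le\rho$ holds on a set of times $t$ of measure $O(\rho^{1/M})$. Hence
$$\int(1-\chi)G\,ds=O(a^4\rho^{1/M}/\varepsilon)=O\big(\eta\,\varepsilon^{1/(10M)-\delta}\big)=o(\eta). \tag{5}$$

Now allow a small distance $\Delta$ from a junction. There the geodesic is a smooth function of $\sqrt\Delta$, and the gaps between multipliers and the divisors obey (3). Only a fixed number of derivatives was used above. So the coordinates are valid for $|z|\le\Delta^{C_0}$, and the constants grow at most like $\Delta^{-C_0}$, for some $C_0\ge1$ depending only on $d$.

Take $\kappa=1/(20C_0)$. The loss $\varepsilon^{-1/20}$ is absorbed in every estimate except possibly (5). But by (3), near the junctions $|\lambda|>\rho$, so (5) receives no contribution there. ∎

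### D. Through a bifurcation

**Lemma 3.** *Exclude initial conditions of unscaled measure $O(\varepsilon^{d-1})$. Across the window $|t-t_*|\le\varepsilon^\kappa$ of a doubling, $J$ doubles up to $O(\varepsilon^{1/10})$. Up to $o(\eta)$, the critical action is halved and the spectator actions are preserved. At a halving the two factors are inverted.*

*Proof.* Work on the double cover of a neighbourhood of the core, where $J$ is twice the action $J$ of the core. At $t_*$ the quadratic part of $K$ is $\omega(J)\big(\sum2\nu_jI_j\pm p^2/2\big)$, the sum being over the spectators.

Give $z$ and $t-t_*$ degree one, and $\varepsilon,\zeta$ degree two. The homological operator is $\omega$ times the sum of a rotation in $\theta$ and the spectator angles and the nilpotent operator $\pm p\,\partial_q$. It is invertible on all harmonics that depend on these angles, up to degree $L_0$. On the remaining terms its image contains every monomial divisible by $p$. The generators can be taken invariant under the deck transformation, which reverses $(q,p)$. We obtain
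$$K=F(J,I,t,\varepsilon,\zeta)\pm\tfrac12\omega(J)p^2+\widetilde V(q^2,J,I,t,\varepsilon,\zeta)+(\text{degree}>L_0). \tag{6}$$
Here $I$ lists the spectator actions, and $V=\pm\omega\widetilde V$ reduces to (2) when $I,\varepsilon,\zeta$ vanish.

In the window, $|z|=O(\varepsilon^{\kappa/2})$. Fix $L_0=L_0(d)$ so large that the remainder and its derivatives up to third order are $O(\varepsilon^{10d})$ there. Then $J$ and $I$ are constant up to $O(\varepsilon^{9d})$. With $u=\pm\omega p$ and with $J,I$ frozen,
$$\frac{dq}{ds}=u+O(\varepsilon^{9d}),\qquad\frac{du}{ds}=-\partial_qV+O(\varepsilon^{9d}). \tag{7}$$
The potential has the form (2), with $t_*$ shifted by $O(\mu+\eta)$.

We exclude the orbits for which $|q|+|p|\le\varepsilon^d$ at some moment in the window. By (7), such an orbit has $|q|+|p|=O(\varepsilon^d)$ at a nearby integer value of $s$. At a fixed $s$ this condition has scaled volume $O(\varepsilon^{2d})$, because the coordinates are canonical for each value of $\zeta$. There are $O(1/\varepsilon)$ such times, and undoing the scaling multiplies volumes by $\varepsilon^{-d}$. By Liouville's theorem the excluded measure is $O(\varepsilon^{d-1})$.

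Let $S$ be the total area, in the $(q,p)$ plane, of the region where $u^2/2+V$ does not exceed its current value. Appendix B shows that $S$ changes by $o(\eta)$ on all remaining orbits.

It remains to compare (6) with (1) at the ends of the window, where $\Delta=\varepsilon^\kappa$. Setting $\varepsilon=\zeta=0$ in the transformation, and $I=\varepsilon=\zeta=0$ in $V$, moves the coordinates and the equilibria by $O((\mu+\eta)\Delta^{-C_0})$. A minimum of $V$ is then a closed orbit of the truncated Hamiltonian. This orbit and its linearization differ from those of the true geodesic by $O(\varepsilon^{9d})$.

Two canonical systems that diagonalize the linearization about the same closed orbit have the same transverse actions up to cubic terms. They have the same $J$ up to quadratic terms, since on the orbit $2\pi J=\oint P\,dx$. Thus, enlarging $C_0$ if necessary, the transverse actions in the two systems differ by $O\big((\mu a+a^3)\Delta^{-C_0}\big)=o(\eta)$.

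Up to $o(\eta)$, therefore, $S$ equals $2\pi$ times the critical action on the core side. It equals $4\pi$ times that action on the other side, where there are two equal wells. The action $J$ of (6) is twice that of the core and equals that of $\gamma'$. ∎

### E. Proof of Theorem 2

Apply Lemmas 2 and 3 alternately along the chain. By (C3), $W$ increases by at most $o(\eta)$ at each junction. This proves the Proposition.

For large $J_0$, (4) gives $J_1\ge\frac32J$, and hence $W_1,Y_1\le J_1^\delta$. So every point that is not excluded returns to $\mathcal T$.

An orbit first excluded in the shell $2^j\le J<2^{j+1}$ reaches that shell within $O(j)$ periods. The period map is injective and preserves measure. The initial conditions that are ever excluded therefore have total measure at most
$$\sum_jO\big(j\,2^{-j(d-1)}\big)<\infty .$$
The rest of $\mathcal T$ has infinite measure. On it the relative errors in the first relation of (4) are summable over the periods, so $v(t)\asymp2^{Dt}v(0)$. ∎

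## III. Main example

We now construct a chain with $D=2$. We first design the exponents and then realize them by tables.

### A. Model states

Parametrize a gliding geodesic by $\theta\in[0,2\pi]$, proportionally to arc length. Let $T,N$ be its tangent and principal normal. Complete them to a frame $(T,N,E_1,\dots,E_n)$ that is a contractible loop in $SO(d)$. The Jacobi equation reads
$$(\partial_\theta+A)^2\xi+R\,\xi=0,\qquad A_{ab}=E_a\cdot E_b',\quad R=R^{\mathsf T}.$$
Two such frames differ by a contractible loop in $SO(n)$. We regard the corresponding *data* $(A,R)$ as equivalent.

Let $g=\lfloor n/2\rfloor\ge5$. In a *model state*, $A$ is a constant rotation at rate $h_j$ in each of $g$ orthogonal planes, and $R=\rho_j^2$ on the $j$-th plane. If $n$ is odd, the last direction has $A=0$ and $R=x_0^2$, and contributes the exponent $x_0$.

The $j$-th plane has exponents $\rho_j\pm h_j$. Write $h_j=i_j+\sigma_j\bar h_j$, with $i_j\in\mathbb Z$, $\sigma_j=\pm1$ and $0<\bar h_j<\frac12$. Modulo $1$ the exponents are $-l_j$ and $r_j$, where
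$$[l_j,r_j]=[\bar h_j-\rho_j,\ \bar h_j+\rho_j].$$
We only use intervals in $[0,\frac12]$.

Up to equivalence, a state is determined by its intervals (and $x_0$), its *parity* $\sum i_j\bmod2$, and its *sign* $\prod\sigma_j$. Indeed, rotating the planes through an even total number of turns is a contractible change of frame. So is permuting the planes, or reversing two of them.

**Doubling.** Suppose one interval ends at $\frac12$ and none contains $\frac14$. Passing to the double cover replaces $(h,\rho)$ by $(2h,2\rho)$. An endpoint $x$ goes to $2x$ if it is below $\frac14$, and to $1-2x$ otherwise. The critical endpoint goes to $0$. If $H$ is the set of intervals above $\frac14$, the new parity is $|H|\bmod2$, and the sign is multiplied by $(-1)^{|H|}$.

**Halving.** Conversely, take a state of odd parity with an endpoint at $0$. Choose *any* set $H$ of an odd number of intervals that includes the one starting at $0$. There is a core with endpoints
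$$(1-x)/2\ \text{ on }H,\qquad x/2\ \text{ elsewhere}, \tag{8}$$
whose double is the given state. The exponent $x_0$ is simply halved. The parity of the core is free, since adding $1$ to one of its rates adds $2$ to a doubled rate. We always take it odd.

All our states will thus have odd parity, and every bifurcation will reverse the sign.

### B. The itinerary

Number the intervals by their left endpoints. We define two convex sets of states with $l_1=0$ and $r_g<\frac12$.

- In $\mathcal P_0$ the intervals are disjoint.
- In $\mathcal P_1$ we have $0<l_2<r_1<r_2$, and there is no other overlap.

In both we require
$$r_1+2l_g<1<r_1+l_g+r_g. \tag{9}$$
If $n$ is odd, let $r=r_1$ in $\mathcal P_0$ and $r=r_2$ in $\mathcal P_1$. We then also require that $x_0$ lie in the gap following $r$, that $x_0>2r$, and that $x_0$ exceed the length of every interval. We count $x_0$ among the endpoints.

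A state is *generic* if $1$ and its endpoints other than $0,\frac12$ are rationally independent.

**Lemma 4.** *Any two generic states of the same $\mathcal P_i$ can be joined, using equally many halvings and doublings, without meeting a resonance of order at most three between the bifurcations.*

*Proof.* The nonzero endpoints are distinct points of $(0,\frac12)$, so they satisfy no relation of order at most two. Join the two states within $\mathcal P_i$ by a path that crosses the hyperplanes
$$k\cdot x=k_0,\qquad|k|=3,\quad k_0\in\{0,\pm1\},$$
finitely often and one at a time. Between crossings, keep $l_1$ positive and very small. A third-order resonance involving $l_1$ would then require a near relation of lower order among the other endpoints, so none occurs.

Just before a crossing, at a generic point, let $l_1\to0$ and halve with a set $H$. Let $k(H)$ be the sum of the entries of $k$ over the endpoints of the intervals in $H$. By (8), the hyperplane becomes
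$$k'\cdot x'=\tfrac12\big(k_0-k(H)\big),$$
where $k'$ is $k$ with its entries on $H$ negated. If $k_0-k(H)$ is odd, this is not a resonance of the core.

No other resonance of order at most three is nearby while the critical endpoint stays just below $\frac12$. One not involving that endpoint would, on multiplication by two, give a second hyperplane through the crossing. One involving it would give a relation of order at most two. So we can cross in the core, and then double again with the same $H$.

It remains to choose $H$. Write $B_1$ for the first interval, and call an interval $B$ odd if $k(\{B\})$ is odd. There are three cases.

1. *Some $B\ne B_1$ is odd.* At most three intervals are odd and $g\ge5$, so there is an even interval $B'\ne B_1$. One of $\{B_1\}$ and $\{B_1,B,B'\}$ has the required parity.
2. *Only $B_1$ is odd.* The set $\{B_1\}$ works if $k_0=0$. Otherwise the relation is $r_1+x+x'=1$, with $x,x'$ endpoints of one interval or both equal to $x_0$. This is excluded by (9).
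3. *No interval is odd.* Then $x_0$ has an odd coefficient, and $\{B_1\}$ works if $k_0=\pm1$. Otherwise $x_0=x\pm x'$, with $x,x'$ endpoints of one interval. This is excluded by the conditions on $x_0$. ∎

Call a generic state *ready* if it satisfies the conditions of $\mathcal P_i$ except that $r_g=\frac12$. Near a ready state, with $l_1>0$ and $r_g<\frac12$, the only resonance of order at most three is
$$2r_g+l_1=1. \tag{10}$$
Crossing it, we can pass in either direction between $\mathcal P_i$ and a bifurcation with $r_g=\frac12$ and $l_1>0$ small. The exponents involved are $r_g$ and $-l_1$, so the resonance vector is $(2,-1)$. It satisfies (C1) if these two modes have weights $1$ and $2$.

We need three ready states. All numbers below are understood to be slightly perturbed to generic values. Let $Z$ have the intervals
$$B_1=[0,\,0.02],\qquad B_2=[b,\,0.03],\qquad B_3=[0.025,\,0.04],$$
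with $b>0$ very small. Its other intervals $B_4,\dots,B_g$ are disjoint, lie in $(0.1,0.4)$, and are shorter than $0.09$. For odd $n$ take $x_0=0.09$.

Halving $Z$ with $H=\{B_1\}$ gives, as $b\to0$, a ready state $U_1$ of $\mathcal P_1$. Halving it with $H=\{B_1,B_3,B_4\}$ gives, as $b\to0$, a ready state $U_0$ of $\mathcal P_0$. In both, the first interval is $[0,0.015]$ and the last is $[0.49,0.5]$, so (9) reads $0.995<1<1.005$.

Let $U_0'$ be a ready state of $\mathcal P_0$ with first interval $[0,0.03]$ and last two intervals $[0.235,0.248]$ and $[0.48,0.5]$. Its other intervals lie in $(0.08,0.2)$ and are shorter than $0.07$. For odd $n$ take $x_0=0.07$. Doubling it with small $l_1>0$ gives the intervals
$$[0,\,0.04],\quad[2l_1,\,0.06],\quad\dots,\quad[0.47,\,0.496].$$
This state lies in $\mathcal P_1$, since (9) reads $0.98<1<1.006$.

One *round* of the itinerary consists of four steps.

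1. Start near $U_1$, cross (10), and double to $Z$.
2. Halve $Z$ with $H=\{B_1,B_3,B_4\}$, and cross (10) backwards near $U_0$, into $\mathcal P_0$.
3. Travel to $U_0'$ by Lemma 4, cross (10), and double into $\mathcal P_1$.
4. Travel to $U_1$ by Lemma 4.

A round has one more doubling than halvings, and so reverses the sign. Two rounds return to equivalent data, with $D=2$.

Give weight $2$ to the mode $l_1$ in $\mathcal P_0$, in $\mathcal P_1$ and near the ready states. Near $Z$, give weight $2$ to the left endpoints of $B_1$ and $B_2$. Give all other modes weight $1$, including every mode of the cores used in Lemma 4.

The critical weight is then always $1$ on the core and $2$ on the doubled geodesic. A spectator weight changes only in the last doubling of step 3, where the old mode $l_1$ drops from $2$ to $1$. So (C1), (C3) and (C4) hold.

### C. Realization by tables

A *pair* is a star-shaped hypersurface together with an embedded gliding geodesic on it. Appendix C proves the following.

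**Lemma 5.**

*(i) Keeping the geodesic of a pair fixed, one can prescribe $R$ arbitrarily, and smoothly in parameters.*

*(ii) Given two pairs and a smooth path of data joining theirs, there is a smooth family of pairs joining them whose linear return maps are, up to conjugacy, uniformly as close as desired to those of the path.*

*(iii) A model state with distinct centres $\bar h_j$ is realized by a pair after an arbitrarily small change of $h$.*

We first realize each bifurcation of the itinerary, starting from a core given by (iii). Let the critical interval have centre $\frac12-\beta$, so that its half-length at the bifurcation is $\beta$. In a frame turning through a suitable half-integer number of revolutions, the critical plane has rotation rate $\pm\beta$. In that frame take
$$R=\operatorname{diag}(\beta^2-\alpha_1,\ \beta^2-\alpha_2).$$
The multipliers in this plane are $-e^{\pm2\pi if}$, where
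$$(f^2+\alpha_1)(f^2+\alpha_2)=4\beta^2f^2 .$$

Fix a small $\alpha_2>0$, and decrease $\alpha_1$ from $\alpha_2$ to a slightly negative value. At $\alpha_1=\alpha_2$ we have a model state with critical endpoint $r<\frac12$. The smaller root $f^2\approx\alpha_1\alpha_2/(4\beta^2-\alpha_2)$ crosses zero transversally. At $\alpha_1=0$ the antiperiodic Jacobi fields form a line, and they have constant length. Thus the multiplier $-1$ has a Jordan block and $a_2\ne0$. The spectators are close to generic values, so they are nonresonant to order $L_0$.

Now displace the wall normally by a multiple of $|\xi|^4$ in a thin tube about the core, where $\xi$ is the transverse Fermi coordinate. The terms of order at most three are unchanged. The longitudinal metric coefficient changes by a multiple of the normal curvature times $|\xi|^4$. Averaging along the antiperiodic field shows that $a_4$ changes by a nonzero constant times the chosen multiple. We may therefore arrange $a_4>0$.

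The new geodesic $\gamma'$ is gliding by continuity. It is embedded because the antiperiodic field never vanishes. Its small exponent has the sign of the $p^2$ term in (6). So does the exponent $2r-1$ of the twice-traversed core before the bifurcation. The small exponent is therefore negative, as in the model.

Next keep $\gamma'$ fixed and replace its $R$ by $R-\lambda\,\mathrm{Id}$, for $0\le\lambda\le\lambda_0$ with $\lambda_0$ small. By Krein's monotonicity theorem [17], simple elliptic exponents decrease when the Hamiltonian decreases. So the small exponent moves away from zero.

Choose $\alpha_2$, and then the final value of $|\alpha_1|$, very small compared with $\lambda_0$. The final data are then as close as we wish to the doubled model state with all eigenvalues of $R$ lowered by $\lambda_0$. That state has a small positive left endpoint. No resonance of order at most three occurs in this piece, apart from the bifurcation itself. A halving is the same piece run backwards.

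Join consecutive pieces by Lemma 5(ii), following the itinerary, and make the motion stationary at the joints. On the compact connecting paths, ellipticity and the absence of third-order resonances other than (10) survive the approximation. We obtain a smooth periodic star-shaped billiard satisfying every condition of a chain except possibly (C2).

Finally, approximate its radial function by one that is real-analytic in space and time. The conditions already obtained persist. On each interval the functions $k\cdot\nu(t)$ with $|k|=4$ are now analytic, and by (3) they are not integers near the ends. So they take integer values only finitely often and to finite order, which is (C2).

Having a chain is an open property, as is being star-shaped with boundary transverse to the rays. Theorem 2 with $D=2$ now gives Theorem 1. ∎

## IV. Conclusions

Exponential Fermi acceleration of a set of infinite measure holds on an open set of smooth billiards in every dimension $d\ge12$. It holds for the exact dynamics and for all positive times. The rate $\ln4$ is the same throughout the open set, because it counts bifurcations. The proof needs no information about the chaotic part of the frozen phase space, so the Markov hypothesis of [6] is not used.

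A chain depends only on the wall near its geodesics, and it is unaffected by rescaling or rigid motion. A tiny copy of our table can be attached to any smooth periodic billiard in $\mathbb R^d$ by a thin neck that avoids these curves. For $d\ge12$, robust exponential acceleration therefore occurs arbitrarily close, in Hausdorff distance, to every such billiard.

The accelerating set lies in a region that narrows as the speed grows, and we claim nothing about almost every orbit. The bound $d\ge12$ comes from the five intervals needed in Lemma 4 and may not be optimal. Whether the conclusion holds for an open set of smooth planar billiards, or generically in any dimension, is not settled here.

## Appendix A

We prove Lemma 1 by a time-dependent version of the formal normal form of [10].

Write the position as $\Gamma(x,t)+yN(x,t)$, with $N$ the inward unit normal, and let $u_N=\partial_t\Gamma\cdot N$. The canonical shift of momenta generated by $y\,u_N$ removes the term linear in $P_y$ from the Hamiltonian. The reflection law becomes $P_y\mapsto-P_y$. After scaling,
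$$H=\tfrac12P_y^2+U_0+yU_1+O(y^2),\qquad U_0=\tfrac12|P|^2+O(\varepsilon),\quad U_1=\mathrm{II}(P,P)+O(\varepsilon).$$
The coefficients are smooth in $(x,P,t,\varepsilon)$.

Give $P_y$ weight one and $y$ weight two, and write $O_j$ for terms of weight at least $j$. We use only generators divisible by $y$. On the wall their flows change only $P_y$, and they do not change the value of $H$. So a reflection always preserves $x$, $P$ and $H$.

A generator proportional to $yP_y\ln U_1$ rescales $y$ and $P_y$ so that
$$H=U_0+U_1^{2/3}\zeta+O_3,\qquad\zeta=\tfrac12P_y^2+y .$$

Suppose that the first term not yet a function of $(x,P,t,\varepsilon,\zeta)$ is $f$, of weight $j\ge3$. A generator $\chi$ of weight $j+1$ changes it by $\pm U_1^{2/3}\partial_{P_y}\chi$, where the derivative is taken at fixed $\zeta$. All other changes have higher weight.

- If $j$ is odd, $f$ is odd in $P_y$. Its primitive is even, and we add a multiple of $\zeta^{(j+1)/2}$ to make it vanish at $P_y^2=2\zeta$.
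- If $j$ is even, we subtract from $f$ its mean over $|P_y|\le\sqrt{2\zeta}$, which is a multiple of $\zeta^{j/2}$. The odd primitive of the difference vanishes at $P_y^2=2\zeta$.

In both cases the primitive is a polynomial divisible by $y$, and it provides $\chi$. By induction, for any $L$,
$$H=K(x,P,t,\varepsilon,\zeta)+O_L .$$
All generators have weight at least three, so $(x,P)$ moves by $O(\zeta^{3/2})$. Also $\zeta^{3/2}=Y(1+O(\sqrt\zeta+\varepsilon))$.

Define $\hat\zeta$ by $K(x,P,t,\varepsilon,\hat\zeta)=H$. Then $\hat\zeta=\zeta+O_L$, and $\hat\zeta$ is continuous at reflections. Between reflections, $d\hat\zeta/ds=O(\hat\zeta^{(L-1)/2})$. Since $\zeta=O(\varepsilon^{0.66})$, a large $L$ gives the stated accuracy for $\zeta$ and for the equations of $(x,P)$. Each flight lasts a time $\asymp\sqrt\zeta$, so collisions do not accumulate. ∎

## Appendix B

We show that $S$ changes by $o(\eta)$ along the solutions of (7) that keep $|q|+|p|>\varepsilon^d$. The argument is a simple case of averaging across a separatrix [13].

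Let $\sigma$ be the time $t$ measured from the shifted bifurcation, oriented so that $V$ has two wells for $\sigma>0$. Reversing time if necessary, assume that $\sigma$ increases. Scale
$$q=\varrho Q,\qquad u=\varrho^2U,\qquad\sigma=\varrho^2\hat\sigma,\qquad \hat s=\varrho s .$$
Areas scale by $\varrho^3$, and $d\hat\sigma/d\hat s=\varepsilon/\varrho^3$. The scaled potential $\widehat V$ is uniformly smooth, with leading part $-|a_2|\hat\sigma Q^2/2+a_4Q^4/4$. The errors in (7) remain $O(\varepsilon^{8d})$ and affect none of the estimates below.

We use the classical adiabatic theorem for one degree of freedom [18]. On a compact family of closed level curves, which may include nondegenerate minima, the enclosed area changes during bounded slow time by at most a constant times the slowness parameter.

**Outer zone.** Let $C_1$ be a large constant. Divide $|\sigma|\ge C_1\eta^{2/3}$ into $O(\ln\frac1\varepsilon)$ blocks on which $\varrho^2\le|\sigma|\le2\varrho^2$. On each block the scaled area is small, so the orbit is near a nondegenerate minimum. The unscaled area therefore changes by $O(\varepsilon)$ per block. The total change is $O(\varepsilon\ln\frac1\varepsilon)=o(\eta)$.

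**Inner zone.** Take $\varrho^3=\eta$ and $|\hat\sigma|\le C_1$. The slowness parameter is $\varepsilon'=\varepsilon^\delta$. The energy $E=U^2/2+\widehat V$ decreases at a rate $\asymp\varepsilon'Q^2$. For fixed small $b>0$, the orbit thus spends a single time interval in the layer $|E|\le b$. Outside this layer the adiabatic theorem shows that the scaled area changes by $O_b(\varepsilon')$.

Inside the layer, the scaled area differs from the area $S_0(\hat\sigma)$ of $\{E\le0\}$ by a quantity that tends to zero with $b$. The function $S_0$ is uniformly continuous and vanishes for $\hat\sigma\le0$. It is therefore enough to show that, for fixed $\sigma_0>0$, the orbit spends little slow time in the layer while $\hat\sigma\ge\sigma_0$.

Choose $Q_0$ so that $-Q\,\partial_Q\widehat V\ge cQ^2$ for $|Q|\le Q_0$ and $\hat\sigma\ge\sigma_0$. For small $b$, the orbit alternates between stays in $|Q|\le Q_0$ and excursions outside. Each complete excursion takes bounded time and lowers $E$ by at least $c\varepsilon'$. During a stay,
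$$\frac{d(QU)}{d\hat s}\ge c(Q^2+U^2)\ge c'\max\{|QU|,\,|E|,\,\varepsilon^{2d}\}.$$
Since $QU$ is bounded, $\int Q^2d\hat s=O(1)$ over the stay, and $E$ changes by $O(\varepsilon')$.

The same inequality shows that every stay lasts $O(\ln\frac1\varepsilon)$. A stay that begins with $|E|\ge C\varepsilon'$ lasts only $O(\ln\frac1{|E|})$. The energies at which the stays begin are $c\varepsilon'$-separated points of $[-b,b]$. Summing over them, the slow time spent in the layer is
$$O\Big(\varepsilon'\ln\frac1\varepsilon+b\ln\frac1b\Big).$$
Letting $\varepsilon\to0$, then $b\to0$, and then $\sigma_0\to0$ proves the claim. ∎

## Appendix C

We prove Lemma 5. Write star-shaped hypersurfaces as $\{e^{\varphi(x)}x:x\in S^{d-1}\}$. Call a closed curve $\gamma$ *admissible* if its radial projection is embedded and its curvature vector has negative scalar product with $\gamma$. This condition is $C^2$-open, and the geodesic of every pair satisfies it.

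**From curves to hypersurfaces.** Let $\gamma$ be admissible. Requiring that the hypersurface contain $\gamma$, with normal $N$ along it, prescribes $\varphi$ and $d\varphi$ along the projected curve. It also makes $\gamma$ a gliding geodesic. The Gauss equation gives
$$\langle R\xi,\xi\rangle=\mathrm{II}(\gamma',\gamma')\,\mathrm{II}(\xi,\xi)-\mathrm{II}(\gamma',\xi)^2,\qquad\mathrm{II}(\gamma',\gamma')>0 .$$
Hence $R$ corresponds bijectively to the transverse Hessian of $\varphi$, which is free.

These jets extend to the sphere by a cutoff, smoothly in parameters. Two extensions of the same jets are joined by linear interpolation. This proves (i), and reduces (ii) and (iii) to statements about curves.

**Connectedness.** Write $\gamma=c/u$, where $c$ is a unit-speed spherical curve and $u>0$. Developing the cone over $c$ onto a plane shows that the curvature condition is $u''+u>0$. So linear interpolation to $u=1$ preserves admissibility. All embedded closed curves in $S^{d-1}$ are isotopic, because $d-1\ge4$.

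Any two admissible curves are therefore joined by a path of admissible curves. The frames can be continued along it. The prescribed final frame can be matched, since it differs from the continued one by a contractible loop.

**Correcting $A$.** Let $\Lambda$ be a large integer, and put
$$\gamma_\Lambda(\theta)=\gamma(\theta)+\Lambda^{-5/2}|\gamma''|\,B(\theta,\Lambda\theta).$$
Here $B(\theta,\vartheta)$ is a trigonometric polynomial in $\vartheta$ with values in the span of the $E_a$. Write $b=\partial_\vartheta^2B=\sum b_aE_a$. Then $\gamma_\Lambda\to\gamma$ in $C^2$.

The new principal normal is the unit vector along $N+\Lambda^{-1/2}b$, up to $O(\Lambda^{-3/2})$. A frame of the new normal space is
$$E_a^\Lambda=E_a-\Lambda^{-1/2}b_aN-\tfrac12\Lambda^{-1}b_a\,b+O(\Lambda^{-3/2}).$$
The remainders have derivatives $O(\Lambda^{-1/2})$. Differentiating gives
$$A^\Lambda_{ac}=A_{ac}+\tfrac12\big(b_a\partial_\vartheta b_c-b_c\partial_\vartheta b_a\big)+O(\Lambda^{-1/2}).$$

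Choose distinct positive integers $k_{ac}$ and take
$$b=\sum_{a<c}\big(\alpha\cos(k_{ac}\vartheta)\,E_a+\beta_{ac}(\theta)\sin(k_{ac}\vartheta)\,E_c\big).$$
The mean over $\vartheta$ of the correction to $A_{ac}$ is $\alpha\beta_{ac}k_{ac}/2$. With $\alpha=1$, it can be made equal to any prescribed antisymmetric matrix function. Thus $A^\Lambda$ is bounded and converges weakly to any desired $A^*$. Solutions of the Jacobi equation, written as a first-order system in $\xi$ and its covariant derivative, converge uniformly. All of this is uniform in parameters.

For (ii), make the paths of curves and of data stationary near their ends, where $A^*=A$. There the $\beta_{ac}$ vanish, and we cut $\alpha$ off to zero. The end curves are then unchanged, and we prescribe $R$ by (i).

For (iii), take $A^*$ to be the constant model matrix. The parallel transport of $A^\Lambda$ is uniformly close to that of $A^*$. Since the centres are distinct, its holonomy is conjugate, by a rotation near the identity, to that of a constant model with nearby $h$. The two connections then differ by a periodic change of frame that is uniformly near the identity, and hence contractible. Prescribing $R$ by (i) completes the proof. ∎
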